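\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\dv}{div}

\title[Higher regularity of triple junctions]{Higher regularity of triple junctions in the Mumford--Shah problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if three $C^{1,\alpha}$ sheets of the discontinuity set of a Mumford--Shah critical point meet along a common boundary, then this boundary is $C^\infty$ for smooth data and real analytic for analytic data. The sheets are less regular than their boundary. They are $C^{3,1/2}$ up to it and have a complete expansion in half-integer powers and logarithms, and we construct minimizers with constant datum for which the exponent $1/2$ cannot be raised. As an application, we obtain the analyticity of the triple lines of minimizers in $\R^3$, and the optimal regularity of the arcs at a triple junction in the plane.
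\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{S:intro}

The structure theorem of Taylor \cite{Ta} asserts that a soap film in $\R^3$ is locally the image, under a $C^{1,\alpha}$ diffeomorphism, of one of three \emph{minimal cones}: a plane, three half-planes meeting at $120^\circ$, or the cone over the edges of a regular tetrahedron. By means of a hodograph transformation, Kinderlehrer, Nirenberg and Spruck \cite{KNS} proved that the curves along which three films meet are real analytic, and that the films are analytic up to these curves (see also \cite{Kr}). The same cones occur in the problem of Mumford and Shah \cite{MS}, where one is given $\lambda\ge0$ and a bounded function $g$ on $\Omega\subset\R^n$ and minimizes
\begin{equation}\label{e:MS}
\mathcal J(u,K)=\int_{\Omega\setminus K}\big(|\nabla u|^2+\lambda(u-g)^2\big)\,dx+\cH^{n-1}(K)
\end{equation}
among closed sets $K$ and functions $u$ on $\Omega\setminus K$. Where $K$ consists of a single sheet, its higher regularity is well understood. The smooth case of the next result is due to Ambrosio, Fusco and Pallara \cite{AFP99}. The analytic case was conjectured by De Giorgi and proved by Koch, Leoni and Morini \cite{KLM}.

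\begin{theorem}\label{T:KLM}
Let $(u,K)$ be a minimizer of \eqref{e:MS}, and suppose that $K$ is a $C^{1,\alpha}$ hypersurface near $x_0$. If $g$ is $C^\infty$, respectively real analytic, then so is $K$ near $x_0$.
\end{theorem}

By \cite{AFP97}, the hypothesis holds at $\cH^{n-1}$-almost every point of $K$. The counterpart of Taylor's theorem was later obtained by Lemenant \cite{Le}. His two main results read as follows.

\begin{theorem}\label{T:Lem}
There is $\e>0$ with the following property. Let $(u,K)$ be a minimizer of \eqref{e:MS} in $\Omega\subset\R^3$, let $x_0\in K$, and let $B_\rho(x_0)\subset\Omega$, with $\rho$ small in terms of $\lambda$, $\|u\|_\infty$ and $\|g\|_\infty$. Assume either that, in $B_\rho(x_0)$, the set $K$ is within Hausdorff distance $\e\rho$ of a minimal cone centered at $x_0$, or that $\int_{B_\rho(x_0)\setminus K}|\nabla u|^2\le\e\rho^2$. Then, near $x_0$, $K$ is the image of a minimal cone under a $C^{1,\alpha}$ diffeomorphism.
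\end{theorem}

Theorem \ref{T:KLM} applies in the interior of the sheets produced by Theorem \ref{T:Lem}, but it says nothing about the triple lines. To our knowledge, nothing beyond $C^{1,\alpha}$ has been known for these curves, so that the analogue of the theorem of Kinderlehrer, Nirenberg and Spruck has remained open. In the plane, $\e$-regularity at triple junctions goes back to David \cite{Dav}, and the Mumford--Shah conjecture on the local structure of $K$ has very recently been proved in \cite{Dea} and \cite{OAI}. Even there, the best result we know of at a triple junction is that the arcs are $C^{1,\alpha}$ up to their common endpoint, and $C^2$ if $\lambda=0$; see \cite[Theorem 1.3.3]{DLF}.

\medskip

In this paper we answer both questions. Theorem \ref{T:main} shows, in every dimension, that a $C^{1,\alpha}$ triple junction of a critical point is smooth if $g$ is smooth and analytic if $g$ is analytic. It also shows that the sheets are $C^{3,1/2}$ up to the junction and gives their complete asymptotic expansion. For minimizers in dimensions two and three, the $C^{1,\alpha}$ hypothesis is supplied by the results just quoted (Theorem \ref{T:min}), whereas for $n\ge4$ it remains an assumption. In Theorem \ref{T:sharp} we construct minimizers, with constant $g$, whose sheets are no better than $C^{3,1/2}$. Thus only half of the picture in \cite{KNS} survives: the junction is analytic, but in general the sheets are not even $C^4$ up to it.

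\medskip

The reason is that $u$ solves a Neumann problem in wedges of opening $2\pi/3$. It therefore has a singularity of order $r^{3/2}$ along the junction, which enters the mean curvature of the sheets. Consequently no transformation can reduce the problem to a regular elliptic boundary value problem, and one has to improve the regularity of the junction without improving that of the sheets. We do so by iterating a Schauder estimate at the edge on tangential derivatives alone, and only afterwards recovering the transversal behavior from two-dimensional slices. We take this treatment of an edge from the work on slit domains of De Silva and Savin \cite{DSS15}, \cite{DSS16} and of Banerjee, Smit Vega Garcia and Zeller \cite{BSZ}. Since our system has no maximum principle, the boundary Harnack inequalities of those papers are replaced by an estimate for the linearized system, whose surface part we decouple into sums and differences as in \cite{Si}. Analyticity comes from majorants on nested domains, in the manner of \cite{Fr}, and the expansions come from the corner analysis of \cite{Ko}. For the analyticity of $C^{1,\alpha}$ singular strata in other variational problems, we refer to the recent preprint \cite{Str} and the references therein.

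\medskip

Section \ref{S:notations} fixes the notation and contains the statement of the main theorem and of the linear estimates behind it. These are proved in Section \ref{S:junction}. In Section \ref{S:HR} we turn to minimizers, and show that the regularity obtained is optimal.

\section{Notation and preliminaries}\label{S:notations}

Let $n\ge2$. A point of $\R^n$ is denoted by $x=(z,y)\in\R^2\times\R^{n-2}$, and we set $r=|z|$ and $L=\{z=0\}$. When $n=2$ the variable $y$ is absent. The index $i$ is taken modulo $3$. With $\omega=2\pi/3$, let
\[
\tau_i=(\cos i\omega,\sin i\omega),\qquad \nu_i=(-\sin i\omega,\cos i\omega),
\]
\[
P_i=\{(s\tau_i,y): s\ge0\},\qquad W_i=\{(a\tau_i+b\tau_{i+1},y):a,b>0\},
\]
and $Y=P_1\cup P_2\cup P_3$. Thus $P_i$ separates $W_{i-1}$ from $W_i$, and $\nu_i$ points into $W_i$. We use $(s,y)$ as coordinates on $P_i$. On $\overline{W_i}$ we put $\ell=a+b$, so that $r\le\ell\le2r$, and we introduce the triangular prisms
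\[
Q_\rho=\{\ell<\rho,\ |y|<\rho\}.
\]

For a function defined on $W_i$, $P_i$ or $L$, the symbols $\|\cdot\|_{0;\rho}$, $[\,\cdot\,]_{\alpha;\rho}$, $\|\cdot\|_{1;\rho}$ and $\|\cdot\|_{1,\alpha;\rho}$ stand for the supremum norm, the H\"older seminorm, and the $C^1$ and $C^{1,\alpha}$ norms over the part of its domain in $Q_\rho$. We set $\|\cdot\|_{\alpha;\rho}=\|\cdot\|_{0;\rho}+[\,\cdot\,]_{\alpha;\rho}$, which is submultiplicative. The norm of a list of functions is the sum of their norms. We write $w|_L$ for the function $w(0,y)$.

A \emph{wedge of opening $\vartheta$} is a set $W=\{r>0,\ 0<\theta<\vartheta\}$, where the polar angle $\theta$ of $z$ is measured from one of the faces. In $W_i$ we measure it from $P_i$.

\begin{definition}\label{d:O}
Let $\mu\ge0$. A function $w$ on a wedge belongs to $\cO^\mu$ if, in a fixed neighborhood of the origin, it is smooth in $\overline W\setminus L$ and
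\[
|(r\D_r)^j\D_\theta^k\D_y^\beta w|\le C_{j,k,\beta}\,r^\mu\qquad\text{for all } j,k,\beta.
\]
The same definition, with $r=s$ and without $\theta$, applies to functions on $P_i$.
\end{definition}

Note that $\cO^{k+1/2}\subset C^{k,1/2}$ for every integer $k\ge0$.

\begin{definition}\label{d:crit}
The set $K$ has a \emph{$C^{1,\alpha}$ triple junction} at $x_0$ if there is a $C^{1,\alpha}$ diffeomorphism $\phi$ of a ball $B$ centered at $0$ onto a neighborhood $\mathcal U$ of $x_0=\phi(0)$, such that $K\cap\mathcal U=\phi(Y\cap B)$. We call $\Sigma_i=\phi(P_i\cap B)$ the \emph{sheets} and $\Gamma=\phi(L\cap B)$ the \emph{junction}, and we set $\Omega_i=\phi(W_i\cap B)$.

The pair $(u,K)$ is \emph{critical} if $u_i=u|_{\Omega_i}\in H^1(\Omega_i)$ and, with $e=|\nabla u|^2+\lambda(u-g)^2$,
\begin{gather}
\int_{\Omega_i}\nabla u\cdot\nabla\varphi+\lambda(u-g)\varphi=0,\label{e:outer}\\
\int_K\dv_KX\,d\cH^{n-1}+\int_{\mathcal U\setminus K}e\dv X-2\nabla u\cdot DX\,\nabla u-2\lambda(u-g)\nabla g\cdot X=0\label{e:inner}
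\end{gather}
for all $i$, all $\varphi\in C^1_c(\mathcal U)$ and all $X\in C^1_c(\mathcal U;\R^n)$.
\end{definition}

These identities say that the first variation of $\mathcal J$ vanishes under perturbations of $u$ and under deformations of the domain. The following is our main theorem.

\begin{theorem}\label{T:main}
Let $n\ge2$, $\lambda\ge0$ and $g\in C^\infty$. Assume that $K$ has a $C^{1,\alpha}$ triple junction at $x_0$ for some $\alpha>0$, and that $(u,K)$ is critical. Then, after an isometry taking $x_0$ to the origin, we have near the origin
\begin{equation}\label{e:param}
\Gamma=\{(\gamma(y),y)\},\qquad \Sigma_i=\{(\gamma(y)+s\tau_i+\psi_i(s,y)\nu_i,\,y): s\ge0\},
\end{equation}
and the following hold there.
\begin{itemize}
\item[(i)] $\Gamma$ is $C^\infty$. If $g$ is real analytic, then $\Gamma$ is real analytic.
\item[(ii)] Each $\Sigma_i$ is $C^{3,1/2}$ up to $\Gamma$, and $u_i\in C^{1,1/2}(\overline{\Omega_i})$.
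\item[(iii)] There is an expansion with smooth coefficients and finite inner sums,
\begin{equation}\label{e:exp}
\psi_i(s,y)\sim\sum_{j=1}^3a_{ij}(y)s^j+\fa_i(y)s^{7/2}+\sum_{j\ge8}\sum_{k\ge0}a_{ijk}(y)s^{j/2}\log^ks.
\end{equation}
That is, for every $\mu$, the difference between $\psi_i$ and a sufficiently long partial sum lies in $\cO^\mu$.
\end{itemize}
\end{theorem}

The linear tool in the proof is a Schauder estimate for the conormal problem in a convex wedge. Estimates of this kind are classical, see \cite{Ko} and \cite{Dau}, and we include a short proof of the form that we need. In the next two statements $W$ is a wedge of opening $\vartheta<\pi$, and
\[
\kappa=\min\{\pi/\vartheta-1,\,1/2\}.
\]

\begin{theorem}\label{T:schauder}
Let $0<\alpha<\kappa$. There are $\e_0,C>0$, depending on $n,\vartheta,\alpha$, such that the following holds. If $\|A-I\|_{C^\alpha(W\cap B_1)}\le\e_0$ and $w\in H^1(W\cap B_1)$ satisfies
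\begin{equation}\label{e:conormal}
\int_W(A\nabla w-F)\cdot\nabla\varphi+F_0\varphi=0\qquad\text{for all }\varphi\in C^1_c(B_1),
\end{equation}
then, with the norms on the right taken over $W\cap B_1$,
\[
\|w\|_{C^{1,\alpha}(W\cap B_{1/2})}\le C\big(\|w\|_{L^2}+\|F\|_{C^\alpha}+\|F_0\|_{L^\infty}\big).
\]
\end{theorem}

This is deduced by perturbation from the case of harmonic functions.

\begin{theorem}\label{T:straight}
Let $h\in H^1(W\cap B_1)$ satisfy \eqref{e:conormal} with $A=I$, $F=0$ and $F_0=0$, and let $\|\nabla h\|_{L^2(W\cap B_1)}\le1$. Then there is a vector $\xi\in L$ such that
\[
|\xi|\le C,\qquad|\nabla h(x)-\xi|\le C|x|^\kappa\quad\text{in }W\cap B_{1/2},
\]
where $C=C(n,\vartheta)$.
\end{theorem}

\section{Regularity along the junction}\label{S:junction}

We first prove Theorem \ref{T:main}, taking Theorems \ref{T:schauder} and \ref{T:straight} for granted; their proofs come at the end of the section. We assume that $x_0=0$, and begin with the Euler--Lagrange equations. Let $N_i$ be the unit normal of $\Sigma_i$ pointing into $\Omega_i$, and let $e_i=e|_{\Omega_i}$.

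\begin{lemma}\label{L:EL}
After decreasing $\alpha$ and shrinking $\mathcal U$, we have $u_i\in C^{1,\alpha}(\overline{\Omega_i})$ and
\begin{equation}\label{e:varifold}
\int_K\dv_KX\,d\cH^{n-1}+\sum_i\int_{\Sigma_i}(e_{i-1}-e_i)\,X\cdot N_i\,d\cH^{n-1}=0
\end{equation}
for all $X\in C^1_c(\mathcal U;\R^n)$. The sheets meet at $120^\circ$, and $N_1+N_2+N_3=0$ on $\Gamma$.
\end{lemma}

\begin{proof}
By \eqref{e:outer} and Moser's estimate, $u_i$ is bounded near $0$. The set $D\phi(0)W_i$ is congruent to a wedge of opening less than $\pi$. On it, $u_i\circ\phi\circ D\phi(0)^{-1}$ solves \eqref{e:conormal} with $A\in C^\alpha$, $A(0)=I$, $F=0$ and $F_0$ bounded. After a dilation, Theorem \ref{T:schauder} gives the first assertion. In particular, the Neumann condition holds pointwise.

In $\Omega_i$ the tensor $eI-2\nabla u\otimes\nabla u$ has divergence $-2\lambda(u-g)\nabla g$, and on $\D\Omega_i$ it maps the normal to $e$ times the normal. Integrating by parts in \eqref{e:inner}, we obtain \eqref{e:varifold}. Given $x_1\in\Gamma$, we insert $X=\rho^{2-n}X_0((x-x_1)/\rho)$ and let $\rho\to0$. The sum in \eqref{e:varifold} is $O(\rho)$, so the tangent cone to $K$ at $x_1$ is stationary. Hence the three unit conormals add up to zero, and therefore form angles of $120^\circ$. The $N_i$ are obtained from them by the same quarter turn in the plane normal to $\Gamma$.
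\end{proof}

From now on $\alpha\in(0,1/2)$ is fixed. After an orthogonal transformation, the tangent half-plane to $\Sigma_i$ at $0$ is $P_i$. Then $\Gamma$ is a $C^{1,\alpha}$ graph $z=\gamma(y)$, and $\Sigma_i$ is a $C^{1,\alpha}$ graph $z\cdot\nu_i=h_i(z\cdot\tau_i,y)$ over $\{z\cdot\tau_i\ge t_i(y)\}$, where $t_i=\gamma\cdot\tau_i$. Set
\[
f_i(s,y)=h_i(s+t_i(y),y),\qquad s\ge0.
\]
These functions vanish at the origin together with their gradients. Since $f_i|_L=\gamma\cdot\nu_i$, we have \eqref{e:param} with
\begin{equation}\label{e:gamma}
\sum_if_i|_L=0,\qquad\gamma=\frac23\sum_if_i|_L\,\nu_i,\qquad\psi_i=f_i-f_i|_L.
\end{equation}

We straighten the three regions by interpolating linearly between points of adjacent sheets which have the same coordinates $(s,y)$. For any triple $f=(f_1,f_2,f_3)$ with $\sum f_i|_L=0$, define $\gamma$ and $\psi_i$ by \eqref{e:gamma}, and put
\[
Ef=\gamma(y)+\frac a\ell\,\psi_i(\ell,y)\,\nu_i+\frac b\ell\,\psi_{i+1}(\ell,y)\,\nu_{i+1}\qquad\text{in }W_i.
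\]

\begin{lemma}\label{L:ext}
The linear operator $E$ commutes with translations in $y$. For $1/4\le\rho\le1$ it satisfies, on each $W_i$,
\[
\|Ef\|_{1;\rho}\le C\|f\|_{1;\rho},\qquad\|Ef\|_{1,\alpha;\rho}\le C\|f\|_{1,\alpha;\rho}.
\]
\end{lemma}

\begin{proof}
Let $\bar f_i=\int_0^1\D_sf_i(t\ell,y)\,dt$, so that $\frac a\ell\psi_i=a\bar f_i$. Then
\begin{equation}\label{e:DE}
\begin{aligned}
\nabla_z(a\bar f_i)&=\bar f_i\nabla a+\frac a\ell\big(\D_sf_i(\ell,y)-\bar f_i\big)\nabla\ell,\\
\nabla_y(a\bar f_i)&=\frac a\ell\big(\nabla_yf_i(\ell,y)-\nabla_yf_i(0,y)\big).
\end{aligned}
\end{equation}
This gives the $C^1$ bound. The factor $a/\ell$ only multiplies $C^\alpha$ functions which vanish on $L$, and on such functions this multiplication is bounded in $C^\alpha$. Indeed, if $|x-x'|\ge r(x)/2$, both values of the product are $O(|x-x'|^\alpha)$, and otherwise one uses $|\nabla(a/\ell)|\le C/r$. The term containing $b$ is treated in the same way.
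\end{proof}

The map $\Phi(x)=x+(Ef(x),0)$ is continuous, of class $C^{1,\alpha}$ on each $\overline{W_i}$, and satisfies $D\Phi(0)=I$. It is therefore bi-Lipschitz near the origin. There it maps $P_i$ onto $\Sigma_i$, and hence $W_i$ onto $\Omega_i$.

The construction commutes with dilations. For small $\e>0$ we replace $K$ by $\e^{-2}K$, keep the names $f,\gamma,\Phi$ for the rescaled objects, and set
\[
v_i=\e^{-1}\big(u_i(\e^2\Phi)-u_i(0)\big),\qquad U=(v_1,v_2,v_3,f_1,f_2,f_3).
\]
Then $\|U\|_{1,\alpha;1}\to0$ as $\e\to0$. Let
\[
J=\det D\Phi,\qquad A=J\,D\Phi^{-1}D\Phi^{-T},\qquad m_i=u_i(0)+\e v_i-g(\e^2\Phi),
\]
and let $e_i$ now denote the rescaled energy density in the new coordinates,
\begin{equation}\label{e:ei}
e_i=J^{-1}A\nabla v_i\cdot\nabla v_i+\e^2\lambda m_i^2.
\end{equation}
In the coordinates $(s,y)$, the gradient of $h_i$ and the flux in the mean curvature operator are, respectively,
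\[
q_i=(q_i^s,q_i^y)=(\D_sf_i,\ \nabla_yf_i-\D_sf_i\nabla t_i),\qquad M_i=\frac{(q_i^s-\nabla t_i\cdot q_i^y,\ q_i^y)}{\sqrt{1+|q_i|^2}}.
\]
Testing \eqref{e:varifold} with fields parallel to $\nu_i$ and supported away from the other sheets, we find
\begin{equation}\label{e:mc}
\dv M_i=e_{i-1}-e_i\qquad\text{in }\{s>0\},
\end{equation}
in the sense of distributions. The $z$-component of $N_i$ is $(\nu_i-\D_sf_i\,\tau_i)/\sqrt{1+|q_i|^2}$. Thus \eqref{e:outer}, \eqref{e:mc}, \eqref{e:gamma} and the identity $\sum N_i=0$ take the following form in $Q_1$:
\begin{equation}\label{e:system}
\left\{
\begin{aligned}
&\int_{W_i}(\nabla v_i-F^i)\cdot\nabla\varphi+F^i_0\varphi=0&&\text{for }\varphi\in C^1_c(Q_1),\\
&\Delta f_i=\dv R^i+R^i_0&&\text{in }\{s>0\},\\
&\textstyle\sum_if_i=0,\qquad\sum_i\D_sf_i\,\tau_i=G&&\text{on }\{s=0\}.
\end{aligned}
\right.
\end{equation}
Here the data $\cN=(F^i,F_0^i,R^i,R^i_0,G)$ are
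\begin{gather*}
F^i=(I-A)\nabla v_i,\qquad F_0^i=\e^3\lambda Jm_i,\qquad R^i=\nabla f_i-M_i,\qquad R^i_0=e_{i-1}-e_i,\\
G=\sum_i(\nu_i-\D_sf_i\,\tau_i)\big((1+|q_i|^2)^{-1/2}-1\big).
\end{gather*}
To describe their structure, we introduce the lists
\[
\bT U=(v_i,\nabla v_i,Ef,DEf,\nabla f_i,\nabla\gamma)_{i=1,2,3},\qquad\bp=(\e,\e x,\bT U),
\]
whose entries are restricted to $P_i$ or $L$ when necessary. By Lemma \ref{L:ext}, the linear operator $\bT$ commutes with translations in $y$, and it is bounded from $C^1$ to $C^0$ and from $C^{1,\alpha}$ to $C^\alpha$ on each $Q_\rho$, $1/4\le\rho\le1$. Inspection of the formulas above shows that
\begin{equation}\label{e:structure}
\cN=\cF(\bp),\qquad\cF(0)=0,\qquad D\cF(0)=0,
\end{equation}
where $\cF$ does not depend on $\e$, is smooth near $0$, and is analytic if $g$ is. Moreover, $\|\bp\|_{\alpha;1}\to0$ as $\e\to0$.

In view of \eqref{e:gamma}, part (i) of Theorem \ref{T:main} is a consequence of the following proposition.

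\begin{proposition}\label{P:tangential}
There is $\eta=\eta(n,\alpha,\cF)>0$ such that, if $\|\bp\|_{\alpha;1}\le\eta$, then $\|\D_y^\beta U\|_{1,\alpha;\rho}<\infty$ for all $\beta$ and all $\rho<1$. If $g$ is analytic, then for some constant $C_*$
\[
\|\D_y^\beta U\|_{1,\alpha;1/4}\le C_*^{|\beta|+1}|\beta|!\qquad\text{for all }\beta.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{P:tangential}]
In this proof $C$ depends only on $n$, $\alpha$ and $\cF$. We first estimate solutions of \eqref{e:system}, regarded as a linear system with arbitrary data.

\begin{lemma}\label{L:linear}
Let $1/4\le\rho<\rho+\delta\le1$, and let $V\in C^{1,\alpha}$ solve \eqref{e:system} in $Q_{\rho+\delta}$ with data $\cN_V\in C^\alpha$. Then
\[
\|V\|_{1,\alpha;\rho}\le C\big([\cN_V]_{\alpha;\rho+\delta}+\delta^{-\alpha}\|\cN_V\|_{0;\rho+\delta}+\delta^{-1-\alpha}\|V\|_{0;\rho+\delta}\big).
\]
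\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:linear}]
We keep the notation of \eqref{e:system}. The sum $f_1+f_2+f_3$ solves a Dirichlet problem in a half-space. A difference $w=f_i-f_j$ solves $\Delta w=\dv R+R_0$, where $R=R^i-R^j$ and $R_0=R^i_0-R^j_0$, together with
\[
\D_sw=\tfrac23\,G\cdot(\tau_i-\tau_j)\qquad\text{on }\{s=0\}.
\]
We add to the $s$-component $R^s$ of $R$ the function $\frac23G\cdot(\tau_i-\tau_j)-R^s|_L$, which depends only on $y$. This does not change $\dv R$, and it makes the normal component of $\nabla w-R$ vanish on $\{s=0\}$. So $w$ is a weak solution of a conormal problem in a half-space. Finally, each $v_i$ solves \eqref{e:conormal} with $A=I$, in a wedge for which $\kappa=1/2$.

We cover $Q_\rho$ by balls of radius comparable to $\delta$. On each ball we apply the rescaled form of Theorem \ref{T:schauder}, or of the classical interior or boundary $C^{1,\alpha}$ estimate. This bounds $\delta^{-\alpha}|\nabla V|$, and the H\"older quotients of $\nabla V$ for points at distance at most $c\delta$, by the asserted right-hand side. The bound on $\delta^{-\alpha}|\nabla V|$ takes care of the remaining pairs of points.
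\end{proof}

\noindent\emph{Step 1: smoothness.} Suppose that the first assertion holds for $|\beta|\le k$, as it does for $k=0$. Fix $|\beta|=k$ and $\rho_1\in(1/4,1)$, and let $V$ be a difference quotient of $\D_y^\beta U$ in one of the variables $y_j$, with small step. Then $V$ solves \eqref{e:system} in $Q_{\rho_1}$, and $\cN_V$ is the corresponding difference quotient of $\D_y^\beta\cF(\bp)$. We claim that
\[
\cN_V=\mathcal A\,\bT V+\mathcal B,\qquad\|\mathcal A\|_{\alpha;\rho_1}\le C\eta,\qquad\|\mathcal B\|_{\alpha;\rho_1}+\|V\|_{0;\rho_1}\le C',
\]
where $C'$ is independent of the step. If $k=0$, then $\mathcal A$ is the average of $D\cF$ on the segment between $\bp$ and its translate. If $k\ge1$, then $\D_y^\beta\cF(\bp)-D\cF(\bp)\D_y^\beta\bp$ is a smooth function of the $y$-derivatives of $\bp$ of order at most $k-1$. We take $\mathcal A=D\cF(\bp)$, and all other terms are controlled by the induction hypothesis. In both cases the bound on $\mathcal A$ follows from \eqref{e:structure}.

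We now combine Lemma \ref{L:linear} with the interpolation inequality
\[
\delta^{-\alpha}\|V\|_{1;\rho+\delta}\le C\big(\|V\|_{1,\alpha;\rho+\delta}+\delta^{-1-\alpha}\|V\|_{0;\rho+\delta}\big).
\]
For $1/4\le\rho<\rho+\delta\le\rho_1$ this gives
\[
\|V\|_{1,\alpha;\rho}\le C\eta\|V\|_{1,\alpha;\rho+\delta}+CC'\delta^{-2}.
\]
We require $C\eta\le1/2$, a condition which does not involve $k$. The standard iteration lemma then yields $\|V\|_{1,\alpha;\rho}\le CC'(\rho_1-\rho)^{-2}$. Letting the step tend to zero completes the induction.

\medskip\noindent\emph{Step 2: analyticity.} For a function or a list $w$, define
\[
\langle w\rangle_k=\frac1{k!}\max_{|\beta|=k}\ \sup_{1/4\le\rho<1/2}\big(\tfrac12-\rho\big)^k\|\D_y^\beta w\|_{\alpha;\rho},
\]
and let $\sigma_k$ be the same expression with $\|\D_y^\beta U\|_{1,\alpha;\rho}$ as its last factor. By Step 1, every $\sigma_k$ is finite. Comparing a derivative with a difference quotient of step $\delta$, we see that
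\[
\|\D_{y_j}w\|_{0;\rho}\le\delta^\alpha[\D_{y_j}w]_{\alpha;\rho+\delta}+\delta^{\alpha-1}[w]_{\alpha;\rho+\delta}.
\]
Let $|\beta|=k\ge2$ and write $\D_y^\beta=\D_{y_j}\D_y^{\beta'}$. We apply Lemma \ref{L:linear} to $\D_y^\beta U$ and then the last inequality, both with $\delta/2$, and obtain
\[
\|\D_y^\beta U\|_{1,\alpha;\rho}\le C\Big([\D_y^\beta\cN]_\alpha+\delta^{-1}[\D_y^{\beta'}\cN]_\alpha+\delta^{-1}[\D_y^\beta U]_\alpha+\delta^{-2}[\D_y^{\beta'}U]_\alpha\Big),
\]
with all seminorms taken on $Q_{\rho+\delta}$. The last two seminorms are bounded by the $C^{1,\alpha}$ norms of $y$-derivatives of $U$ of orders $k-1$ and $k-2$, respectively. Choose $\delta=(\frac12-\rho)/(k+1)$. Since $(1+1/k)^k\le3$, we get
\begin{equation}\label{e:rec}
\sigma_k\le C\big(\langle\cN\rangle_k+\langle\cN\rangle_{k-1}+\sigma_{k-1}+\sigma_{k-2}\big),\qquad k\ge2.
\end{equation}

By the Leibniz rule, $\langle w_1w_2\rangle_k\le\sum_{j=0}^k\langle w_1\rangle_j\langle w_2\rangle_{k-j}$. By \eqref{e:structure}, the Taylor series of $\cF$ is majorized by that of $\Theta(\sum_jp_j)$, where $\Theta(\zeta)=C\zeta^2/(1-C\zeta)$. Hence the coefficients of the formal series $\sum_k\langle\cN\rangle_kt^k$ are bounded by those of $C\,\Theta(C\sum_k\langle\bp\rangle_kt^k)$. We also have $\langle\bp\rangle_0\le\eta$, $\langle\bp\rangle_1\le C(1+\sigma_1)$, and $\langle\bp\rangle_k\le C\sigma_k$ for $k\ge2$.

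Let $Z_N(t)=t+\sum_{k=1}^N\sigma_kt^k$. The coefficients of order at most $N$ in a composite series depend only on those of order at most $N$ in the inner one. So, if $\eta$ is small, $t\ge0$ and $Z_N(t)\le\eta$, then
\[
\sum_{k=1}^N\langle\cN\rangle_kt^k\le C\big(\Theta(C\eta+CZ_N(t))-\Theta(C\eta)\big)\le C\eta Z_N(t).
\]
For such $t$ we have $t\le\eta$, and summation of \eqref{e:rec} gives
\[
Z_N(t)\le(1+\sigma_1+C\sigma_0)\,t+C\eta Z_N(t).
\]
If $C\eta\le1/2$, it follows that $Z_N(t)\le C_1t$ as long as $Z_N(t)\le\eta$, where $C_1$ is independent of $N$. By continuity, $Z_N(t_0)\le\eta$ for $t_0=\eta/(2C_1)$ and all $N$. Thus $\sigma_k\le\eta\,t_0^{-k}$ for $k\ge1$, which is the desired bound.
\end{proof}

We fix $\e$ so small that Proposition \ref{P:tangential} applies, and turn to the directions normal to the junction. For $\mu\in\{0,\frac34,\frac74,\frac{11}4,\dots\}$, let $\mu^+$ be the next element of this sequence. Let $\cE^\mu$ be the space of functions which differ by an element of $\cO^\mu$ from a finite sum
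\[
\sum_{0\le j<2\mu}\ \sum_{k\ge0}c_{jk}(\theta,y)\,r^{j/2}\log^kr,
\]
where the $c_{jk}$ are smooth and only $k=0$ is allowed when $j\le3$. In particular, $\cE^0=\cO^0$. We use the same notation on $P_i$.

The following properties are immediate, the one concerning composition being Taylor's formula. The space $\cE^\mu$ is an algebra, and $r\cE^\mu\subset\cE^{\mu^+}\subset\cE^\mu$. It is stable under $r\D_r$, $\D_\theta$ and $\D_y$, under composition with smooth functions, and under the radial averages $w\mapsto\int_0^1t^jw(tz,y)\,dt$, $j\ge0$. It is also preserved by the substitution $s=\ell$, and by changes of variables $(a,b)\mapsto(\kappa_1(y)a,\kappa_2(y)b)$ with $\kappa_1,\kappa_2$ smooth and positive.

\begin{proposition}\label{P:expansion}
For every $\mu$ as above, the entries of $\bp$ belong to $\cE^\mu$. Each entry $w$ other than the $\nabla_zv_i$ satisfies $w-w|_L\in r\cE^\mu$.
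\end{proposition}

We shall use the following lemma on the two-dimensional Neumann problem with the parameter $y$. Its proof is postponed.

\begin{lemma}\label{L:model}
Consider a wedge of opening $\vartheta$. Let $\mu_j=j\pi/\vartheta$ for $j\ge0$, and let $\mu>0$.
\begin{itemize}
\item[(a)] Assume that $\mu\notin\{\mu_j\}$. If $w\in\cO^0$, $r^2\Delta_zw\in\cO^\mu$, and $\D_\theta w\in\cO^\mu$ on both faces, then there are smooth functions $c_j$ such that
\[
w-\sum_{\mu_j<\mu}c_j(y)\,r^{\mu_j}\cos\mu_j\theta\in\cO^\mu.
\]
The bounds in the conclusion depend only on $\mu$, $\vartheta$ and the bounds in the hypotheses.
\item[(b)] Suppose that $r^2\Delta_zw$, and $\D_\theta w$ on the faces, are prescribed to be $r^\mu$ times polynomials in $\log r$ of degree at most $N$, with smooth coefficients. Then there is a solution $w$ of the same form. Its degree is at most $N$ if $\mu\notin\{\mu_j\}$, and at most $N+1$ otherwise.
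\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:expansion}]
\emph{Step 1: the equations on slices.} By Proposition \ref{P:tangential}, all $y$-derivatives of $\bp$ are H\"older continuous. Equation \eqref{e:mc} then shows that the $s$-component of $M_i$ is $C^1$. This component is a smooth function of $\D_sf_i$ and of the $C^1$ functions $\nabla_yf_i$ and $\nabla\gamma$, and its derivative with respect to $\D_sf_i$ is close to $1$. Hence $f_i\in C^2$, and
\begin{equation}\label{e:ode}
\D_s^2f_i=\Psi_i\big(\nabla f_i,\nabla\gamma,\nabla_y\nabla f_i,\nabla^2\gamma,e_{i-1}-e_i\big),
\end{equation}
where $\Psi_i$ is smooth, and linear in its last three arguments. Let
\[
\chi_i(s,y)=\int_0^1(1-t)\,\D_s^2f_i(ts,y)\,dt,
\]
so that $(s\D_s+1)(s\D_s+2)\chi_i=\D_s^2f_i$. In $W_i$ we have
\begin{equation}\label{e:E2}
Ef=\gamma+a\big(\D_sf_i|_L+\ell\chi_i(\ell,y)\big)\nu_i+b\big(\D_sf_{i+1}|_L+\ell\chi_{i+1}(\ell,y)\big)\nu_{i+1}.
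\end{equation}

Next, we write $v=v_i$ and split $A$ into blocks according to the variables $z$ and $y$. Integrating by parts in $y$ in the first line of \eqref{e:system}, we see that for each fixed $y$
\begin{equation}\label{e:slice}
\dv_z\big(A^{zz}\nabla_zv+A^{zy}\nabla_yv\big)=F_0^i-\dv_y\big(A^{yz}\nabla_zv+A^{yy}\nabla_yv\big)
\end{equation}
holds weakly, and that the vector field on the left has zero normal component on both faces. This field is continuous up to $L$, so
\begin{equation}\label{e:tangent}
\big(A^{zz}\nabla_zv+A^{zy}\nabla_yv\big)\big|_L=0.
\end{equation}

\medskip\noindent\emph{Step 2: $\bp\in\cO^0$.} We say that $w\in\cS^j$ if, for every $\beta$ and every $\rho<1$, the functions $z\mapsto\D_y^\beta w(tz,y)$ are bounded in $C^{j,\alpha}(\{1/2\le\ell\le1\})$, uniformly for $0<t\le\rho$ and $|y|\le\rho$. These spaces are algebras, stable under $\D_y$ and under composition with smooth functions, and their intersection is contained in $\cO^0$. We know that $\bp\in\cS^0$.

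Assume that $\bp\in\cS^j$. By \eqref{e:ode}, $\D_s^2f_i\in\cS^j$. Therefore $\nabla f_i\in\cS^{j+1}$ and $\chi_i\in\cS^{j+2}$, and \eqref{e:E2} shows that $Ef$, $DEf$ and $A$ belong to $\cS^{j+1}$. So do $v$ and its $y$-derivatives, because their $z$-gradients are in $\cS^j$.

It remains to treat $\nabla_zv$. We prove the rescaled $C^{j+1,\alpha}$ bounds for $\nabla_zw$, where $w=\D_y^\beta v$, by induction on $|\beta|$. Differentiating \eqref{e:slice} in $y$ gives a conormal problem
\[
\dv_z(A^{zz}\nabla_zw+H)=H_0,\qquad H_0\in\cS^j.
\]
The field $H$ is a sum of products of $y$-derivatives of $A$ with $y$-derivatives of $v$, or with terms $\nabla_z\D_y^{\beta'}v$, $|\beta'|<|\beta|$. It therefore satisfies the rescaled $C^{j+1,\alpha}$ bounds. The functions $t^{-1}(w(tz,y)-w(0,y))$ are uniformly bounded, since $w$ is Lipschitz. The classical Schauder estimates on annular sectors bound them in $C^{j+2,\alpha}$, as required. Thus $\bp\in\cS^{j+1}$.

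\medskip\noindent\emph{Step 3: from $\cE^\mu$ to $\cE^{\mu^+}$.} Assume that $\bp\in\cE^\mu$. By \eqref{e:ode}, $\D_s^2f_i$ and $\chi_i$ belong to $\cE^\mu$. Radial integration and \eqref{e:E2} show that $w-w|_L\in r\cE^\mu$ for every entry $w$ of $\bp$ other than the $\nabla_zv_i$. Hence these entries lie in $\cE^{\mu^+}$, and $A-A|_L\in r\cE^\mu$.

Let $A^0(y)=A^{zz}|_L$, and put
\[
H=(A^{zz}-A^0)\nabla_zv+A^{zy}\nabla_yv,\qquad w=v+z\cdot(A^0)^{-1}H|_L.
\]
Then $H-H|_L\in r\cE^\mu$, and the field on the left of \eqref{e:slice} equals $A^0\nabla_zw+H-H|_L$. Consequently $\dv_z(A^0\nabla_zw)\in\cE^\mu$, and on the faces the normal component of $A^0\nabla_zw$ lies in $r\cE^\mu$.

Here we use the angle condition at every point of $\Gamma$. On $L$, the vectors $D\Phi^{-T}\nabla a$ and $D\Phi^{-T}\nabla b$ are inner normals to the two faces of $\Omega_i$. By Lemma \ref{L:EL}, they form the same angle as $\nabla a$ and $\nabla b$. So there are smooth positive functions $\kappa_1(y),\kappa_2(y)$ such that the Gram matrix of $(\kappa_1\nabla a,\kappa_2\nabla b)$ with respect to $A^0(y)$ equals the Euclidean Gram matrix of $(\nabla a,\nabla b)$. The change of variables $(a,b)\mapsto(\kappa_1a,\kappa_2b)$ preserves $W_i$ and turns $A^0$ into the identity. In the new variables,
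\[
r^2\Delta_zw\in r^2\cE^\mu\quad\text{in }W_i,\qquad\D_\theta w\in r^2\cE^\mu\quad\text{on the faces}.
\]

We apply Lemma \ref{L:model} with $\mu_j=3j/2$. Part (b) removes the explicit terms of the data. These have order at least $2$, and they carry no logarithms below order $4$. Hence the functions subtracted from $w$ carry no logarithms below order $3$. The remaining data belong to $\cO^{2+\mu}\subset\cO^{1+\mu^+}$, and $1+\mu^+$ is not a multiple of $3/2$. Part (a) now shows that $\nabla_zw\in\cE^{\mu^+}$, and the same follows for $\nabla_zv$. In view of Step 2, the proposition follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Only (ii) and (iii) remain. By Proposition \ref{P:expansion}, $\nabla_zv_i-\nabla_zv_i|_L\in\cO^{1/2}$, while all other entries of $\bp$ differ from their values on $L$ by elements of $\cO^1$. Hence $D\Phi^{-T}\nabla v_i\in C^{0,1/2}$. As $\Phi$ is bi-Lipschitz, $u_i\in C^{1,1/2}(\overline{\Omega_i})$.

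Modulo $\cO^1$, formula \eqref{e:ei} gives
\[
e_i-e_i|_L\equiv2\Big(J^{-1}\big(A^{zz}\nabla_zv_i+A^{zy}\nabla_yv_i\big)\Big)\Big|_L\cdot\big(\nabla_zv_i-\nabla_zv_i|_L\big),
\]
and the right-hand side vanishes by \eqref{e:tangent}. So the energy density has no term of order $1/2$, although $\nabla v_i$ may have one. By \eqref{e:ode}, $\D_s^2f_i-\D_s^2f_i|_L\in\cO^1$. Since $\D_s^2f_i\in\cE^\mu$ for all $\mu$, we conclude that
\[
\D_s^2f_i\sim b_0(y)+b_2(y)s+b_3(y)s^{3/2}+\sum_{j\ge4}\sum_kb_{jk}(y)s^{j/2}\log^ks.
\]
Integrating twice and undoing the dilation, we obtain \eqref{e:exp}. In particular, $\psi_i$ is the sum of a smooth function and an element of $\cO^{7/2}\subset C^{3,1/2}$.
\end{proof}

It remains to prove the linear results, beginning with the harmonic case.

\begin{proof}[Proof of Theorem \ref{T:straight}]
We may assume that $h$ has mean zero. The problem is invariant under translations in $y$. Difference quotients and Caccioppoli's inequality therefore show that each $\D_y^\beta h$ is a weak solution, with $H^1$ norm controlled in smaller balls. By Moser's estimate, $|\D_y^\beta h|\le C_\beta$ in $W\cap B_{7/8}$. Even reflection across the faces, and interior estimates on balls of radius comparable to $r$, give $h\in\cO^0$ in $W\cap B_{3/4}$ with uniform bounds. Thus $r^2\Delta_zh=-r^2\Delta_yh\in\cO^2$.

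We apply Lemma \ref{L:model}(a) in $\{r\le1/2,\ |y|\le1/2\}$, with some $\mu\in(3/2,2)\setminus\{\mu_j\}$. This yields $h-c_0(y)\in\cO^{1+\kappa}$, and the theorem follows with $\xi=(0,\nabla c_0(0))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:schauder}]
We normalize the sum of the norms on the right to be $1$. Caccioppoli's inequality then bounds $\nabla w$ in $L^2(W\cap B_{7/8})$. Fix $x_0\in L\cap B_{1/2}$, let $D_\rho=W\cap B_\rho(x_0)$, and set
\[
\Xi=\{\xi\in\R^n:A(x_0)\xi-F(x_0)\in L\},\qquad\mathsf E(\xi,\rho)=\rho^{-\alpha}\Big(\frac1{|D_\rho|}\int_{D_\rho}|\nabla w-\xi|^2\Big)^{1/2}.
\]
Constant vectors in $L$ do not contribute to \eqref{e:conormal}. Hence, for $\xi\in\Xi$, the function $\tilde w=w-\xi\cdot x$ solves \eqref{e:conormal} with $A$ replaced by $I$ and $F$ replaced by
\[
(I-A)\nabla\tilde w-(A-A(x_0))\xi+F-F(x_0).
\]
For $\rho\le1/4$, let $h$ minimize the Dirichlet integral in $D_\rho$ among functions equal to $\tilde w$ on $W\cap\D B_\rho(x_0)$. Testing with $\tilde w-h$ shows that the quadratic mean of $\nabla(\tilde w-h)$ on $D_\rho$ is at most $C\rho^\alpha(\e_0\mathsf E(\xi,\rho)+\e_0|\xi|+1)$.

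Let $\xi'\in L$ be the vector associated with $h$ by the rescaled Theorem \ref{T:straight}. Then $\bar\xi=\xi+A(x_0)^{-1}\xi'$ belongs to $\Xi$, and $|\bar\xi-\xi-\xi'|\le C\e_0|\xi'|$. For $t\le1/2$ we deduce that $|\bar\xi-\xi|\le C\rho^\alpha\mathsf E(\xi,\rho)$ and
\[
\mathsf E(\bar\xi,t\rho)\le(Ct^{\kappa-\alpha}+C_t\e_0)\,\mathsf E(\xi,\rho)+C_t(1+\e_0|\xi|).
\]
We iterate this, starting from $\xi_0=A(x_0)^{-1}F(x_0)$, and write $\mathsf E_k=\mathsf E(\xi_k,t^k/4)$. Then $|\xi_k|\le C+C\max_{j<k}\mathsf E_j$. Choosing first $t$ and then $\e_0$ small, we get $\mathsf E_{k+1}\le\frac12\max_{j\le k}\mathsf E_j+C$. So the $\mathsf E_k$ are bounded, and $\xi_k$ converges to some $\xi(x_0)\in\Xi$ with
\[
|\xi(x_0)|\le C,\qquad\mathsf E(\xi(x_0),\rho)\le C\quad\text{for }\rho\le1/4.
\]
Comparing overlapping balls, we also obtain $|\xi(x_0)-\xi(x_1)|\le C|x_0-x_1|^\alpha$.

Finally, let $x\in W\cap B_{1/2}$, with projection $x_0$ on $L$ and $r=|x-x_0|\le1/8$. The function $w-\xi(x_0)\cdot x$ solves \eqref{e:conormal} with $F$ replaced by $F-F(x_0)-(A-A(x_0))\xi(x_0)$, a $C^\alpha$ field which vanishes at $x_0$. For small $c=c(\vartheta)$, the ball $B_{2cr}(x)$ meets at most one face. The classical estimates at scale $r$ then give
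\[
|\nabla w-\xi(x_0)|\le Cr^\alpha,\qquad[\nabla w]_\alpha\le C\qquad\text{in }W\cap B_{cr}(x).
\]
Together with the H\"older continuity of $\xi$ and the classical estimates away from $L$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:model}]
In both parts we may assume that $\D_\theta w=0$ on the faces, after subtracting the boundary data multiplied by suitable smooth functions of $\theta$. Let $t=\log r\le t_0$, so that $r^2\Delta_z=\D_t^2+\D_\theta^2$.

(a) Let $H=r^2\Delta_zw$. The coefficients of $w$ and $H$ in the basis $\cos\mu_j\theta$ satisfy
\[
\D_t^2w_j-\mu_j^2w_j=H_j,\qquad|H_j|\le Ce^{\mu t},
\]
and $w_j$ is bounded. If $\mu_j<\mu$, this forces
\[
w_j=c_j(y)e^{\mu_jt}+\int_0^\infty\frac{\sinh\mu_jt'}{\mu_j}\,H_j(t-t',y)\,dt',
\]
where the kernel is read as $t'$ for $j=0$. The integral belongs to $\cO^\mu$, and evaluation at $t_0$ shows that $c_j$ is smooth. If $\mu_j>\mu$, the maximum principle on the half-line gives
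\[
|w_j(t,y)|\le|w_j(t_0,y)|\,e^{\mu_j(t-t_0)}+\frac{Ce^{\mu t}}{\mu_j^2-\mu^2}.
\]
Since $|w_j(t_0,y)|\le Cj^{-2}$, the sum $w^\perp$ of these modes is $O(e^{\mu t})$. The same argument applies to all derivatives of $w$ in $t$ and $y$. The derivatives of $w^\perp$ involving $\theta$ are then estimated from the equation and the Neumann condition.

(b) For $w=e^{\mu t}p$ we must solve $(\D_\theta^2+\mu^2)p+(2\mu\D_t+\D_t^2)p=q$, where $q$ is a polynomial in $t$. If $\mu\notin\{\mu_j\}$, the first operator is invertible under Neumann conditions. The second commutes with it and is nilpotent on polynomials of bounded degree, so their sum is invertible. If $\mu=\mu_j$, the same holds on the orthogonal complement of $\cos\mu_j\theta$. The remaining scalar equation $2\mu\D_tp_j+\D_t^2p_j=q_j$ has a polynomial solution of degree at most $N+1$.
\end{proof}

\section{Higher regularity of triple junctions in the Mumford--Shah problem}\label{S:HR}

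Let $\Omega\subset\R^n$ be bounded and open, $g\in L^\infty(\Omega)$ and $\lambda\ge0$. A pair $(u,K)$ is \emph{admissible} if $K$ is relatively closed in $\Omega$, $u\in H^1_{\rm loc}(\Omega\setminus K)$ and $\mathcal J(u,K)<\infty$. By a \emph{minimizer} we mean an admissible pair, with $u$ bounded, whose energy does not exceed that of any admissible pair which agrees with it outside a compact subset of $\Omega$. As is customary, we assume that $K$ is \emph{reduced}, meaning that every ball centered on $K$ meets it in a set of positive $\cH^{n-1}$ measure.

Minimizers are obtained from the weak formulation, in which $u\in SBV(\Omega)$ and $K$ is replaced by the jump set $S_u$. We refer to \cite{AFP00} for this theory, including Ambrosio's compactness and lower semicontinuity theorems. By \cite{DCL}, a bounded weak minimizer gives the minimizer $(u,\overline{S_u})$, with $\cH^{n-1}(\overline{S_u}\setminus S_u)=0$ in $\Omega$. Moreover, the density bound $\cH^{n-1}(K\cap B_\rho(x))\ge c\rho^{n-1}$ holds uniformly for $x\in K$ and small balls $B_\rho(x)\subset\Omega$.

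\begin{theorem}\label{T:min}
Let $(u,K)$ be a minimizer, and let $g$ be real analytic, respectively $C^\infty$.
\begin{itemize}
\item[(a)] Let $n=3$, and let $x_0$ satisfy either hypothesis of Theorem \ref{T:Lem}. Near $x_0$, the set $K$ is a disjoint union of finitely many surfaces and curves, all of them real analytic, respectively $C^\infty$, and of at most one tetrahedral point. Along each curve three surfaces meet at $120^\circ$, and they are locally $C^{3,1/2}$ up to the curve.
\item[(b)] Let $n=2$. At every triple junction of $K$, the three arcs are $C^{3,1/2}$ up to their common endpoint.
\end{itemize}
In both cases, near each triple point, $u$ is $C^{1,1/2}$ up to $K$ from each side, and \eqref{e:exp} holds.
\end{theorem}

\begin{proof}
In case (a), Theorem \ref{T:Lem} shows that near $x_0$, with the exception of at most one point, $K$ is locally either a $C^{1,\alpha}$ surface or a $C^{1,\alpha}$ triple junction. In case (b), the junction is $C^{1,\alpha}$ by \cite[Theorem 1.3.3]{DLF}. Comparison with $(u+t\varphi\mathbf 1_{\Omega_i},K)$, and with the image of $(u,K)$ under $x\mapsto x+tX(x)$, gives \eqref{e:outer} and \eqref{e:inner}. We apply Theorem \ref{T:main} at the triple points and Theorem \ref{T:KLM} on the surfaces.
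\end{proof}

To see that these exponents are optimal, we first compute the singular coefficient in the plane.

\begin{proposition}\label{P:coefficient}
In Theorem \ref{T:main}, let $n=2$ and $\bar m_i=u_i(0)-g(0)$. In the original scale, there are constants $c_i$ such that
\begin{equation}\label{e:u2}
u_i\circ\Phi=u_i(0)+c_i\,r^{3/2}\cos\frac{3\theta}2+\frac{\lambda\bar m_i}4\,r^2+\cO^{5/2},
\end{equation}
and the coefficient of $s^{7/2}$ in \eqref{e:exp} is
\[
\fa_i=-\frac{2\lambda}5\big(c_{i-1}\bar m_{i-1}+c_i\bar m_i\big).
\]
In particular, if $\lambda c_1\bar m_1\ne0$, then one of the arcs is not $C^{3,\sigma}$ up to the junction for any $\sigma>1/2$.
\end{proposition}

\begin{proof}
Let $v=u_i\circ\Phi$. By Proposition \ref{P:expansion} and \eqref{e:tangent}, $D\Phi-I\in\cO^1$ and $\nabla v\in\cO^{1/2}$. Hence $\Delta v-\lambda\bar m_i\in\cO^{1/2}$, and $\D_\theta v\in\cO^{5/2}$ on the faces. Lemma \ref{L:model}(a), applied to $v-\lambda\bar m_ir^2/4$ with $\mu=5/2$, gives \eqref{e:u2}.

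With the upper sign on $P_i$ and the lower sign on $P_{i+1}$, it follows that
\begin{align*}
|\nabla u_i|^2\circ\Phi&=\tfrac94c_i^2s\pm\tfrac32\lambda c_i\bar m_is^{3/2}+\cO^2,\\
\lambda(u_i-g)^2\circ\Phi&=(\text{an affine function of }s)\pm2\lambda c_i\bar m_is^{3/2}+\cO^2.
\end{align*}
By \eqref{e:mc}, $\psi_i''=e_{i-1}-e_i+\cO^2$. Comparing the coefficients of $s^{3/2}$, we find
\[
\tfrac{35}4\,\fa_i=-\tfrac72\lambda\big(c_{i-1}\bar m_{i-1}+c_i\bar m_i\big).
\]
The last assertion follows from $\fa_1+\fa_2-\fa_3=-\frac45\lambda c_1\bar m_1$.
\end{proof}

\begin{remark}
If $n=2$ and $\lambda=0$, one gains a derivative. Indeed, $e_i\in\cO^1$, so $\psi_i\in\cO^3$ and $D\Phi-I\in\cO^2$. Lemma \ref{L:model}(a) with $\mu=7/2$ improves the remainder in \eqref{e:u2} to $\cO^3$. Thus $e_i=\frac94c_i^2s+\cO^{5/2}$ on the faces, and the arcs are $C^{4,1/2}$.
\end{remark}

We must still show that $\lambda c_1\bar m_1\ne0$ can occur for a minimizer, and not merely for a critical point. The calibrated triple junctions of \cite{ABD} and \cite{Mo} have straight arcs, so we perturb the first of them.

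\begin{theorem}\label{T:sharp}
For every $n\ge2$ there is a minimizer, with $\lambda=1$ and $g$ constant, which has a $C^{1,\alpha}$ triple junction with the following property. For every $\sigma>1/2$, one of the sheets fails to be $C^{3,\sigma}$ up to the junction, and $u_1$ fails to be $C^{1,\sigma}$ up to the junction.
\end{theorem}

\begin{proof}
Let first $n=2$ and $g\equiv4$. Let $u^0$ be equal to $1,2,3$ on $W_1,W_2,W_3$, respectively. We use two known results.
\begin{itemize}
\item[(A)] A function which is constant on each $W_i$ minimizes $\int|\nabla w|^2+\cH^1(S_w)$ in a disc centered at $0$, for its own boundary values, provided that its three values are sufficiently far apart \cite[Section 4]{ABD}. So there is $\Lambda$ such that
\[
\Lambda\int_{B_2}|\nabla w|^2+\cH^1(S_w)\ge6
\]
for all $w\in SBV(B_2)$ with $w=u^0$ outside $B_1$.
\item[(B)] Consider minimizers in $B_\rho$ with $\lambda=1$ and $|u|\le\|g\|_\infty=4$, and let $\rho\to0$. Suppose that $\int_{B_{\rho/2}}|\nabla u|^2$ and the Hausdorff distance between $K\cap\overline B_{\rho/2}$ and $Y\cap\overline B_{\rho/2}$ are $o(\rho)$. Then $(\rho^{-1}K)\cap B_{1/4}$ is the image of $Y\cap B_{1/4}$ under diffeomorphisms which tend to the identity in $C^{1,\alpha}$, for some $\alpha>0$. This is the $\e$-regularity theorem for triple junctions \cite[Theorem 3.1.2]{DLF}.
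\end{itemize}

\smallskip\noindent\emph{Step 1: construction.} Let $h=r^{3/2}\cos(3\theta/2)$ in $W_1$ and $h=0$ in $W_2\cup W_3$. For small $\rho$ set $\delta=\rho^{3/4}$, and let $u^\rho$ minimize
\[
\frac1\rho\int_{B_2}|\nabla w|^2+\rho\int_{B_2}(w-4)^2+\cH^1(S_w)
\]
among all $w\in SBV(B_2)$ with $w=u^0+\delta h$ outside $B_1$. By truncation, $0\le u^\rho\le4$. The function $u^\rho(\cdot/\rho)$ defines a minimizer of $\mathcal J$ in $B_\rho$, and we claim that it has the required property when $\rho$ is small.

Comparison with $u^0+\delta h$ gives
\[
\frac1\rho\int_{B_2}|\nabla u^\rho|^2+\cH^1(S_{u^\rho})\le\frac{\delta^2}\rho\int_{B_2}|\nabla h|^2+6+C\rho.
\]
Let $T$ be a smooth function which equals $j$ near $j$, for $j=1,2,3$. Applying (A) to $T(u^\rho)$, we get $\cH^1(S_{u^\rho})\ge6-C\int_{B_2}|\nabla u^\rho|^2$. Since $\delta^2/\rho=\rho^2/\delta^2=\rho^{1/2}$, these two inequalities imply
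\begin{equation}\label{e:energy}
\limsup_{\rho\to0}\frac1{\delta^2}\int_{B_2}|\nabla u^\rho|^2\le\int_{B_2}|\nabla h|^2,\qquad\cH^1(S_{u^\rho})\to6.
\end{equation}

\smallskip\noindent\emph{Step 2: the limit of the discontinuity sets.} Any subsequential $L^1$ limit $u^*$ of $u^\rho$ belongs to $SBV(B_2)$, equals $u^0$ outside $B_1$, and satisfies $\nabla u^*=0$ and $\cH^1(S_{u^*})\le6$. Cutting at generic levels in $(1,2)$ and $(2,3)$, we obtain a partition $(E_1,E_2,E_3)$ which agrees with $(W_1,W_2,W_3)$ outside $B_1$, and whose interfaces are contained in $S_{u^*}$ up to a null set.

We use the paired calibration of \cite{LM}. Let $n_i$ be the normal to the interface between $E_{i-1}$ and $E_i$, pointing into $E_i$. By the divergence theorem, the integrals of $\nu_i\cdot n_i$ over these interfaces add up to $6$. Hence $n_i=\nu_i$ almost everywhere, and $\mathbf 1_{E_i}$ is nondecreasing in the directions $\tau_i$ and $\tau_{i+1}$. A point of $W_{i-1}$ or $W_{i+1}$ can be moved out of $B_1$ in one of these directions without leaving its sector. So $E_i\subset W_i$ for each $i$. It follows that $S_{u^*}=Y\cap B_2$ up to a null set, and $u^*=u^0$.

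By \eqref{e:energy} and lower semicontinuity on open sets, the length measure of $S_{u^\rho}$ converges weakly to that of $Y$ in $B_2$. The density bound then gives $\overline{S_{u^\rho}}\to Y$ in the Hausdorff sense, locally in $B_1$. Since also $\int|\nabla u^\rho|^2=O(\rho^{3/2})$, (B) applies.

\smallskip\noindent\emph{Step 3: the limit of the functions.} Let $w^\rho=(u^\rho-1)/\delta$, and consider its truncation to $[-4,4]$ on $W_1\cap B_2$. By Step 2, the length of its jump set tends to zero on compact subsets of this open sector. By \eqref{e:energy} and Ambrosio's theorem, every subsequential limit lies in $H^1(W_1\cap B_2)$, equals $h$ outside $B_1$, and has Dirichlet integral at most that of $h$. But $h$ is harmonic and satisfies the Neumann condition on the faces, so it is the only such function. As $|h|<3$ in $B_2$, we conclude that $w^\rho\to h$ in measure on $W_1\cap B_2$.

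In each of the three regions near the junction, $u^\rho$ solves $\Delta u^\rho=\rho^2(u^\rho-4)$ with the Neumann condition. We straighten these regions by the diffeomorphisms in (B), subtract the mean values, and apply Theorem \ref{T:schauder}. With \eqref{e:energy}, this gives $|\nabla u^\rho|\le C\delta$ in a fixed disc about the origin. The curvature of the arcs is the jump of $\rho^{-1}|\nabla u^\rho|^2+\rho(u^\rho-4)^2$, so it is $O(\rho^{1/2})$ there.

We perform a rigid motion, tending to the identity, which places the junction at $0$ with tangent cone $Y$. The map $\Phi$ of Section \ref{S:junction} is then defined in a fixed disc $B_{r_0}$, and $|D\Phi-I|\le C\rho^{1/2}r$ by \eqref{e:DE}. The functions $v=w^\rho\circ\Phi$ are uniformly Lipschitz in $W_1\cap B_{r_0}$, and hence converge to $h$ uniformly. They solve \eqref{e:conormal} there with
\[
|A-I|\le C\rho^{1/2}r,\qquad F=0,\qquad|F_0|\le C\rho^{5/4}.
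\]

\smallskip\noindent\emph{Step 4: the singular coefficient.} Let $c^\rho$ be the coefficient of $r^{3/2}\cos(3\theta/2)$ in $v$, which exists by \eqref{e:u2}. Take a radial cutoff function $\chi\in C_c^\infty(B_{r_0})$ equal to $1$ near $0$. For small $t>0$ set
\[
\zeta_t=\chi\min\{r^{-3/2},t^{-3}r^{3/2}\}\cos\frac{3\theta}2,\qquad\zeta_0=\chi\,r^{-3/2}\cos\frac{3\theta}2.
\]
The function $\Delta\zeta_0$ is bounded in $W_1$, and vanishes where $\chi$ is constant. Green's formula gives
\[
\int_{W_1}\nabla v\cdot\nabla\zeta_t=3t^{-3/2}\int_0^{\omega}v(t,\theta)\cos\frac{3\theta}2\,d\theta-\int_{W_1}v\,\Delta\zeta_0.
\]
As $t\to0$, the first term on the right tends to $\pi c^\rho$. We have $|\zeta_t|+r|\nabla\zeta_t|\le Cr^{-3/2}$, which is integrable in the plane. The equation for $v$ therefore shows that the left-hand side is $O(\rho^{1/2})$, uniformly in $t$. The same computation for $h$ gives $\int_{W_1}h\,\Delta\zeta_0=\pi$. Hence
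\[
\pi(c^\rho-1)=\int_{W_1}(v-h)\,\Delta\zeta_0+O(\rho^{1/2})\to0.
\]
For small $\rho$ we thus have $c_1\ne0$, while $\bar m_1\to-3$. The assertion for $n=2$ follows from Proposition \ref{P:coefficient}.

\smallskip\noindent\emph{Step 5: higher dimensions.} We extend the planar minimizer to $B_\rho\times(0,1)^{n-2}$, independently of $y$. Any competitor, after truncation to $[0,4]$, is an $SBV$ function, and almost all of its slices $\{y=\text{const}\}$ are competitors for the planar problem. By Fubini's theorem and the coarea formula on its jump set, its energy is at least the integral of the energies of these slices. So the extension is a minimizer. Its sheets are cylinders over the planar arcs, which completes the proof.
\end{proof}

\end{document}
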